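\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\M}{\mathsf{M}}
\newcommand{\Kp}{\mathcal{K}_+}
\newcommand{\Vol}{{\rm Vol}}
\newcommand{\hh}{\mathfrak{h}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Middle-dimensional non-squeezing for symmetric convex symplectic balls and sharp lower bounds for the Gromov width}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the Gromov width of a smooth, strongly convex, centrally symmetric body in $\R^{2n}$, and of each of its linear symplectic reductions, is at least twice the first conjugate time of its characteristic flow. It follows that if such a body is a symplectic ball, then its symplectic projections and reductions, in every dimension, contain balls of every smaller capacity. This middle-dimensional non-squeezing is false for general symplectic balls. As an application, every centrally symmetric convex body $K$ has Gromov width at least $2/\|J\|_{K^\circ\to K}$, and the constant $2$ is optimal. The recent theorem that symmetric polar products have Gromov width $4$, and with it the symmetric Mahler inequality, is recovered as a special case.
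\end{abstract}

\tableofcontents

\section{Introduction and main results}\label{sec:1}

In this paper $n\ge2$, and $\R^{2n}$ has coordinates $z=(q,p)$, the complex structure $J(q,p)=(-p,q)$ and the symplectic form $\omega_0=dq\wedge dp=\langle J\cdot,\cdot\rangle$. The action of a path $x$ is $A(x)=\int_x\lambda_0$, where $\lambda_0=\frac12(q\,dp-p\,dq)$. For a convex body $K$ with $0$ in its interior, $j_K$, $h_K$ and $K^\circ$ denote the Minkowski functional, the support function and the polar body, and $H_K:=j_K^2$. We call $K$ \textsf{symmetric} if $K=-K$. Let $\Kp(\R^{2n})$ be the set of symmetric convex bodies whose boundary is $C^\infty$ and has positive Gauss curvature. Such a body is \textsf{Zoll} if all characteristics on its boundary are closed and have the same primitive action. This is the case if it is a symplectomorphic image of a closed ball.

The \textsf{Gromov width} $c_G(K)$ is the supremum of $\pi r^2$ over the open balls $B^{2n}(r)$ which embed symplectically into $K$. It is the smallest normalized symplectic capacity. We write $c_Z$ for the largest one, the cylindrical capacity, and $c_{\rm EHZ}(K)$ for the least action of a closed characteristic on $\partial K$.

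Clarke's dual principle makes $c_{\rm EHZ}$ accessible to convex geometry. It yields the Brunn--Minkowski inequality of Artstein-Avidan and Ostrover \cite{AAO08}, and its generalization by Jin and Lu \cite{JinLu} to the extended capacities $c^\Psi_{\rm EHZ}$. The main question about these dynamical quantities is whether they force $K$ to be large. Viterbo \cite{Vi00} conjectured that $n!\,\Vol(K)\ge c_{\rm EHZ}(K)^n$, which would follow from $c_G(K)=c_{\rm EHZ}(K)$. Haim-Kislev and Ostrover \cite{HKO} found a non-symmetric counterexample and asked about the symmetric case, which contains Mahler's conjecture \cite{AAKO14}. The inequality is known for bodies $C^2$-close to a ball \cite{AB23,ABE} and, among other special classes, for bodies in $\R^4$ with quaternionic symmetry \cite{CT26}. Recently OpenAI \cite{OAI} proved $c_G(\Delta\times\Delta^\circ)=4$ for all symmetric convex bodies $\Delta\subset\R^n$, and hence the symmetric Mahler conjecture.

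We shall construct symplectic balls from the second variation of the dual functional for $\Psi=-I_{2n}$. The results are stated in the next three subsections.

\subsection{Gromov width and conjugate points}

For $K\in\Kp(\R^{2n})$ let $\varphi_K^t$ be the flow of $J\nabla H_K$ on $\R^{2n}\setminus\{0\}$. On $\partial K$ it is the characteristic flow parametrized by action.

\begin{definition}
The \textsf{first conjugate time} of $K\in\Kp(\R^{2n})$ is
$$
\tau(K):=\inf\{t>0\mid \det(D\varphi_K^t(z)+I_{2n})=0\ \hbox{for some}\ z\in\partial K\}.
$$
\end{definition}

For the unit ball $\tau=\pi/2$. In general $0<2\tau(K)\le c_{\rm EHZ}(K)$, with equality if $K$ is Zoll (Proposition~\ref{prop:Zoll}).

Let $C\subset\R^{2n}$ be a coisotropic subspace of dimension $n+k$, where $1\le k\le n$. The convex body
$$
K_C:=(K\cap C)/C^{\omega}
$$
in the $2k$-dimensional symplectic space $C/C^\omega$ is called a \textsf{linear reduction} of $K$. For $C=\R^{2n}$ it is $K$ itself. Our first main result is the following.

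\begin{theorem}\label{th:main}
For every $K\in\Kp(\R^{2n})$ and every linear reduction $K_C$ we have
\begin{equation}\label{e:main}
c_G(K_C)\ge2\tau(K).
\end{equation}
In particular $n!\,\Vol(K)\ge(2\tau(K))^n$. Equality holds in this volume inequality if and only if $K$ is Zoll.
\end{theorem}

The volume inequality is a symplectic counterpart of Berger's isoembolic inequality \cite{Be80}, which bounds the volume of a Riemannian manifold from below by its injectivity radius.

\subsection{Middle-dimensional non-squeezing}

For a symplectic subspace $V\subset\R^{2n}$ of dimension $2k$, let $P_V$ be the projection onto $V$ along $V^\omega$. Volumes in $V$ are measured by $\omega_0^k/k!$. If $L$ is a Lagrangian subspace of $V^\omega$, then
\begin{equation}\label{e:shadow}
K_{V\oplus L}\subset P_VK.
\end{equation}
By Gromov's theorem \cite{Gr85}, the inequality
\begin{equation}\label{e:middle}
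\Vol\big(P_V\psi(B^{2n}(r))\big)\ge\Vol\big(B^{2k}(r)\big)
\end{equation}
holds for every symplectomorphism $\psi$ when $k=1$. Abbondandolo and Matveyev \cite{AM13}, using a construction of Guth, showed that for $2\le k\le n-1$ the left side can be arbitrarily small. Abbondandolo and Benedetti \cite{AB23} proved (\ref{e:middle}) for $\psi$ close to a linear map. Our second main result needs no closeness assumption, and it produces embedded balls.

\begin{theorem}\label{th:shadow}
If $K\in\Kp(\R^{2n})$ is Zoll, then
$$
c_G(K_C)\ge c_{\rm EHZ}(K)\quad\hbox{and}\quad c_G(P_VK)\ge c_{\rm EHZ}(K)
$$
for every linear reduction $K_C$ and every symplectic subspace $V\ne\{0\}$. In particular, (\ref{e:middle}) holds for all $1\le k\le n$ whenever $\psi(\overline{B^{2n}(r)})\in\Kp(\R^{2n})$.
\end{theorem}

Both bounds are equalities for the round ball and, in the second case, a complex subspace $V$. Reductions of symmetric symplectic balls were proposed by Karasev \cite{Ka19} as a route to Mahler's conjecture. He conjectured that they contain balls of the same radius, and in the convex case he proved the corresponding volume bound for $k=n-1$. Theorem~\ref{th:shadow} gives the balls in the convex case, for all $k$ and with an arbitrarily small loss of radius.

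The proof also gives a Brunn--Minkowski type inequality for the Gromov width. Here $D+_pK$ is the body with support function $(h_D^p+h_K^p)^{1/p}$.

\begin{corollary}\label{cor:BM}
For $D,K\in\Kp(\R^{2n})$ and $p\ge2$,
$$
c_G(D+_pK)^{p/2}\ge(2\tau(D))^{p/2}+(2\tau(K))^{p/2}.
$$
If $D$ and $K$ are Zoll, the right side equals $c_G(D)^{p/2}+c_G(K)^{p/2}$.
\end{corollary}

\subsection{Arbitrary symmetric convex bodies}

For a symmetric convex body $K\subset\R^{2n}$, not necessarily smooth, put
$$
\|J\|_{K^\circ\to K}:=\max\{\langle Ju,v\rangle\mid u,v\in K^\circ\}.
$$
Gluskin and Ostrover \cite[Theorem~1.6]{GO16} proved that
\begin{equation}\label{e:GO}
\frac1{\|J\|_{K^\circ\to K}}\le c_{\rm EHZ}(K)\le c_Z(K)\le\frac4{\|J\|_{K^\circ\to K}},
\end{equation}
and Akopyan and Karasev \cite{AK18} replaced the numerator $1$ by $2+1/n$. These estimates give no lower bound for $c_G$. We shall see that every symmetric convex body contains a large projection of a reduction of a Zoll body. This leads to our third main result.

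\begin{theorem}\label{th:J}
Every symmetric convex body $K\subset\R^{2n}$ satisfies
$$
c_G(K)\ge\frac2{\|J\|_{K^\circ\to K}},
$$
and no larger constant than $2$ is valid in all dimensions. Consequently $c_Z(K)\le2c_G(K)$, and every symplectically self-polar body $K=JK^\circ$ has Gromov width at least $2$.
\end{theorem}

\begin{remark}
\begin{description}
\item[(i)] On the way we deduce the equality $c_G(\Delta\times\Delta^\circ)=4$ of \cite{OAI} from Theorem~\ref{th:shadow}; see Corollary~\ref{cor:polar}. No result of \cite{OAI} is used.
\item[(ii)] We do not settle Viterbo's conjecture for all symmetric bodies. Theorem~\ref{th:main} gives $c_G(K_C)=c_{\rm EHZ}(K_C)$ whenever $2\tau(K)=c_{\rm EHZ}(K_C)$, but $2\tau(K)$ can be smaller.
\end{description}
\end{remark}

The proof of Theorem~\ref{th:main} has two parts. Before the first conjugate time, the first Fourier coefficient of $q(t)$ along an orbit, taken in any parametrization of time, is a system of complex coordinates in which $\omega_0$ is tame. We then average $\omega_0$ in these coordinates over the origin of time, and let the parametrization degenerate. This joins a round ball to the given body through symplectic forms, and tameness gives the sign needed to control Moser's isotopy. Producing balls by deforming forms which are positive on complex lines is a classical idea; see \cite{MP94}, and \cite{OAI} for polar products.

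\medskip
\noindent{\bf Organization of the paper.} Section~\ref{sec:2} treats conjugate points and the linear estimate. Theorems~\ref{th:main}, \ref{th:shadow} and Corollary~\ref{cor:BM} are proved in Section~\ref{sec:3}, and Theorem~\ref{th:J} in Section~\ref{sec:4}.

\section{Conjugate points and the extended capacity for $\Psi=-I_{2n}$}\label{sec:2}

We need the following form of Clarke's dual principle. A path $\eta$ on $[0,T]$ is \textsf{antiperiodic} if $\eta(T)=-\eta(0)$. The Legendre transform of $H_K$ is $H_K^*=h_K^2/4$.

\begin{theorem}[{\cite[Theorem~2.6 and Lemma~3.3]{JinLu}}]\label{th:Clarke}
Let $K$ be a convex body with $0$ in its interior, and let $\Psi\in{\rm Sp}(2n,\R)$. The least positive action of a generalized characteristic $x:[0,T]\to\partial K$ with $x(T)=\Psi x(0)$ is
$$
c^\Psi_{\rm EHZ}(K)=\min\Big\{\int_0^1H_K^*(-J\dot\eta)\,dt\ \Big|\ \eta\in W^{1,2},\ \eta(1)=\Psi\eta(0),\ A(\eta)=1\Big\}.
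$$
\end{theorem}

If $K$ is symmetric, an antiperiodic characteristic followed by its negative is closed. Hence
\begin{equation}\label{e:double}
c_{\rm EHZ}(K)\le2c^{-I_{2n}}_{\rm EHZ}(K).
\end{equation}

\subsection{The linear estimate}

A two-form $\omega$ on a complex vector space is \textsf{tame} if $\omega(v,iv)>0$ for all $v\ne0$.

\begin{lemma}\label{lem:linear}
Let $S(t)$, $0\le t\le\pi$, be a continuous path of positive definite symmetric matrices, and let $\dot g=JSg$, $g(0)=I_{2n}$. Suppose that $\det(g(t)+I_{2n})\ne0$ for all $t\in[0,\pi]$.
\begin{description}
\item[(i)] $\omega_0(v,g(\pi)v)>0$ for all $v\ne0$.
\item[(ii)] Let $\vartheta$ be an increasing diffeomorphism of $[0,\pi]$ onto an interval of length $\pi$, and let $\pi_q(q,p)=q$. Then the real linear map
$$
B:\R^{2n}\to\C^n,\qquad Bv=\int_0^\pi\pi_q(g(t)v)\,e^{-i\vartheta(t)}\,d\vartheta(t),
$$
is invertible, and $(B^{-1})^*\omega_0$ is tame.
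\end{description}
\end{lemma}

\begin{proof}
Reparametrizing time preserves the hypotheses, and a constant phase does not affect the conclusion. So we may assume $\vartheta(t)=t$. Extend $\langle\cdot,\cdot\rangle$ and $\omega_0$ complex bilinearly to $\C^{2n}$, and put $\hh(v)=i\omega_0(\bar v,v)\in\R$.

\medskip
\noindent{\bf Step 1}.\quad{\it The index form is positive.} This is a standard argument, cf.\ \cite[Section~I.4]{Ek90}. For $0<T\le\pi$ let
$$
(G_Tu)(t)=\frac12\int_0^T{\rm sgn}(t-s)\,JS(s)u(s)\,ds
$$
be the antiperiodic primitive of $JSu$. The operator $G_T$ is compact and self-adjoint on $L^2([0,T],\C^{2n})$ for the norm $(\int\langle Su,\bar u\rangle\,dt)^{1/2}$. The top of its spectrum is continuous in $T$ and tends to $0$ as $T\to0$. It never equals $1$, since $G_Tu=u$ means that $u$ is an antiperiodic solution of $\dot u=JSu$. Thus, with $\eta=G_\pi u$,
\begin{equation}\label{e:index}
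Q(u):=\int_0^\pi\langle\bar u-\bar\eta,Su\rangle\,dt=\int_0^\pi\omega_0(\bar u-\bar\eta,\dot\eta)\,dt>0\qquad\hbox{for }u\ne0.
\end{equation}
For $u=g(\cdot)v$ with $v$ real we have $u-\eta=\frac12(u(0)+u(\pi))$, and so $Q(u)=\omega_0(v,g(\pi)v)$. This proves (i).

\medskip
\noindent{\bf Step 2}.\quad{\it Let $y\ne0$ be a complex solution of $\dot y=JSy$, and expand it in $L^2(0,\pi)$ as $y=\sum_{m\ {\rm odd}}y_me^{imt}$. Then}
\begin{equation}\label{e:first}
\frac{\pi^2}4\,\hh(y_1)>\hh(y(0)).
\end{equation}
The function $\hh(y(t))$ is constant, so Parseval's identity gives $\hh(y(0))=\sum_m\hh(y_m)$. For an integer $l\ne0$ take $u=fy$ in (\ref{e:index}), where $f=e^{2ilt}-1$. Since $f(0)=f(\pi)=0$, the path $\zeta=u-\eta$ is antiperiodic. Moreover $\dot\zeta=\dot fy$, so that
$$
\zeta=\sum_m\frac{2l}{m+2l}\,y_me^{i(m+2l)t}.
$$
Writing $\dot\eta=\dot u-\dot\zeta$ and integrating by parts, we obtain
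\begin{align*}
0<Q(u)&=-\int_0^\pi\dot{\bar f}f\,\omega_0(\bar y,y)\,dt-\int_0^\pi\omega_0(\bar\zeta,\dot\zeta)\,dt\\
&=2\pi l\,\hh(y(0))-\pi\sum_m\frac{4l^2}{m+2l}\hh(y_m)=2\pi\sum_m\frac{lm}{m+2l}\hh(y_m).
\end{align*}
Divide by the positive number $2\pi l(2l+1)$ and sum over $l\ne0$. The double series converges absolutely, because $|y_m|=O(1/|m|)$ and
$$
\sum_l\frac{|m|}{|2l+1||2l+m|}=O(\log(2+|m|)).
$$
Therefore
$$
0<\sum_m\Big(\sum_{l\in\Z}\frac m{(2l+1)(2l+m)}-1\Big)\hh(y_m).
$$
The inner sum is $\pi^2/4$ for $m=1$, and it telescopes to $0$ for every other odd $m$. This is (\ref{e:first}).

\medskip
\noindent{\bf Step 3}.\quad{\it Proof of (ii).} Let $v,v'\in\R^{2n}$, not both zero, satisfy $Bv'=iBv$, and put $y=g(\cdot)(v+iv')$. The $q$-component of $y_1$ is $(Bv+iBv')/\pi=0$, so $\hh(y_1)=0$. Since $\hh(y(0))=-2\omega_0(v,v')$, (\ref{e:first}) gives $\omega_0(v,v')>0$. The choice $v'=0$ shows that $B$ is injective, and the general case is tameness.
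\end{proof}

\subsection{Zoll bodies}

The maps $\varphi_K^t$ are odd and positively homogeneous of degree one. Thus $D\varphi_K^t(z)z=\varphi_K^t(z)$, and they preserve $\lambda_0$. After a rescaling of time, Lemma~\ref{lem:linear}(i) gives
\begin{equation}\label{e:twist}
\omega_0(v,D\varphi_K^t(z)v)>0\quad\hbox{and}\quad\omega_0(z,\varphi_K^t(z))>0\qquad(0<t<\tau(K),\ v,z\ne0).
\end{equation}

\begin{proposition}\label{prop:Zoll}
For $K\in\Kp(\R^{2n})$ we have $0<2\tau(K)\le c_{\rm EHZ}(K)$. The body $K$ is Zoll if and only if $\varphi_K^{\tau(K)}=-{\rm id}$, and in this case $2\tau(K)=c_{\rm EHZ}(K)$.
\end{proposition}

\begin{proof}
Compactness of $\partial K$ gives $\tau(K)>0$. If an orbit $x$ has period $2T$, then
\begin{equation}\label{e:halves}
\omega_0(x(0),x(T))+\omega_0(x(T),x(2T))=0,
\end{equation}
and so $T\ge\tau(K)$ by (\ref{e:twist}). This proves the inequality. It also shows that if $\varphi_K^{\tau(K)}=-{\rm id}$, then all orbits have minimal period $2\tau(K)$.

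Conversely, let $K$ be Zoll and $T=c_{\rm EHZ}(K)/2$. We first show that all orbits are symmetric, cf.\ \cite{AK18}. By Theorem~\ref{th:Clarke} and (\ref{e:double}),
$$
I(\eta):=\int_0^TH_K^*(-J\dot\eta)\,dt-A(\eta)\ge0
$$
for all antiperiodic $\eta$ on $[0,T]$. For an orbit $x$ and $\eta=x-\frac12(x(0)+x(T))$ we have $\int_0^TH_K^*(-J\dot\eta)\,dt=A(x|_{[0,T]})$, whence $I(\eta)=\frac12\omega_0(x(0),x(T))$. So both terms in (\ref{e:halves}) are nonnegative, and both vanish. Thus $\eta$ minimizes $I$. The Euler--Lagrange equation reads $\eta=\nabla H_K^*(-J\dot\eta)=x$. Hence $\varphi_K^T=-{\rm id}$.

Put $S=D^2H_K(x)$. The second variation of $I$ at $x$,
$$
\int_0^T\big(\langle S^{-1}J\dot\zeta,J\dot\zeta\rangle-\omega_0(\zeta,\dot\zeta)\big)\,dt,
$$
is nonnegative on Lipschitz antiperiodic paths $\zeta$. Suppose that $\dot y=JSy$ and $y(t_0)=-y(0)$ with $0<t_0<T$. The second variation vanishes at $\zeta(t)=y(\min\{t,t_0\})$. So $\zeta$ lies in its kernel, which means $\dot\zeta=JS\zeta$ almost everywhere. On $(t_0,T)$ this forces $\zeta=0$, and so $y=0$. Therefore $\tau(K)=T$.
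\end{proof}

\subsection{Homogeneous maps and forms}

On a punctured vector space, a map or vector field is called \textsf{homogeneous} if it is positively homogeneous of degree one, and a two-form if its coefficients are of degree zero. A homogeneous map $\R^{2n}\setminus\{0\}\to\R^{2n}$ with everywhere invertible differential has no zeros, by Euler's identity. It induces a covering of the simply connected sphere $S^{2n-1}$, and hence is a diffeomorphism of $\R^{2n}\setminus\{0\}$.

\begin{lemma}\label{lem:Moser}
Let $\sigma$ be a homogeneous symplectic form on $\C^k\setminus\{0\}$.
\begin{description}
\item[(i)] If $\sigma$ is tame and invariant under $w\mapsto e^{i\theta}w$, there is a homogeneous diffeomorphism which pulls $\sigma$ back to $\omega_0$ and the function $\sigma_w(w,iw)$ back to $|w|^2$.
\item[(ii)] If closed homogeneous forms $\sigma_j$ converge uniformly to $\sigma$, then for large $j$ there are homogeneous diffeomorphisms $g_j$ with $g_j^*\sigma=\sigma_j$ and $|g_j(w)-w|\le o(1)|w|$.
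\end{description}
\end{lemma}

\begin{proof}
A closed homogeneous two-form $\beta$ has the primitive $\frac12\beta_w(w,\cdot)$. Apply Moser's method with these primitives to the segment from $\omega_0$ to $\sigma$ in (i), and from $\sigma_j$ to $\sigma$ in (ii). Both segments consist of nondegenerate forms. The Moser vector field is homogeneous, hence complete. In (i) its flow commutes with dilations and rotations, so it preserves the vector fields $w$ and $iw$. In (ii) the Moser vector field is bounded by $o(1)|w|$.
\end{proof}

\section{Proofs of Theorems~\ref{th:main}, \ref{th:shadow} and Corollary~\ref{cor:BM}}\label{sec:3}

\subsection{Construction of the balls}

The additional term $R$ below is only needed for the equality case. By Lemma~\ref{lem:linear}(i), the choice $R=0$ is always allowed.

\begin{proposition}\label{prop:ball}
Let $H$ be a positive multiple of $H_K$, where $K\in\Kp(\R^{2n})$, and let $\phi^t$ be the flow of $J\nabla H$. Suppose that $\det(D\phi^t(z)+I_{2n})\ne0$ for all $z\ne0$ and $0\le t\le\pi$. Let $R\ge0$ be a quadratic form on $\R^n$ such that
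\begin{equation}\label{e:R}
\omega_0(z,\phi^\pi(z))\ge2\pi R\big(\tfrac12\pi_q(z-\phi^\pi(z))\big)\qquad\hbox{for all }z\ne0.
\end{equation}
Then for $e>0$ and $1\le k\le n$, the reduction of $\{H(q,p)+R(q)\le e\}$ by $C=\{q_{k+1}=\dots=q_n=0\}$ has Gromov width at least $2\pi e$.
\end{proposition}

\begin{proof}
For $z\ne0$ define $x_z:\R\to\R^{2n}$ by
$$
x_z(t)=\phi^t(z)\quad(0\le t<\pi),\qquad x_z(t+\pi)=-x_z(t),
$$
and let $q_z=\pi_qx_z$. Since $H$ is even, $x_z$ solves Hamilton's equation outside $\pi\Z$, where it may jump. Its one-sided values at $0$ are
$$
x^+=(q^+,p^+)=z,\qquad x^-=(q^-,p^-)=-\phi^\pi(z).
$$
We proceed in five steps.

\medskip
\noindent{\bf Step 1}.\quad{\it A family of tame coordinate systems.} For $\rho\ge0$ let $\vartheta_\rho$ be the increasing diffeomorphism of $\R$ with $\vartheta_\rho(0)=0$ and $\tan\vartheta_\rho(t)=e^\rho\tan t$. It commutes with translation by $\pi$. For $\theta\in\R$ put
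\begin{equation}\label{e:W}
W_{\theta,\rho}(z)=\int_{-\pi/2}^{\pi/2}q_z(\theta+t)\,e^{-i\vartheta_\rho(t)}\,d\vartheta_\rho(t)\in\C^n.
\end{equation}
The integrand is $\pi$-periodic in $t$, so we may also integrate over $0\le\theta+t\le\pi$. This shows that $W$ is smooth in $(\theta,\rho,z)$ and that Lemma~\ref{lem:linear}(ii) applies to $DW_{\theta,\rho}(z)$. Hence $W_{\theta,\rho}$ is a homogeneous diffeomorphism onto $\C^n\setminus\{0\}$. If $\Pi_{\theta,\rho}$ denotes its inverse, then
$$
\omega_{\theta,\rho}:=\Pi_{\theta,\rho}^*\omega_0\quad\hbox{is tame}.
$$
Since $W_{\theta,\rho}$ is odd and $W_{\theta+\pi,\rho}=-W_{\theta,\rho}$, we have $\Pi_{\theta+\pi,\rho}=-\Pi_{\theta,\rho}$.

We claim that
\begin{equation}\label{e:CR}
\partial_\theta W-2i\sinh\rho\;\partial_\rho W=i\cosh\rho\;W-i\sinh\rho\;\overline W.
\end{equation}
As (\ref{e:W}) is an integral against a smooth kernel, it suffices to check this with $q_z$ replaced by a smooth function $q$ such that $q(t+\pi)=-q(t)$. The function $f(\vartheta)=q(\theta+\vartheta_\rho^{-1}(\vartheta))$ satisfies
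$$
\partial_\theta f=(\cosh\rho+\sinh\rho\cos2\vartheta)f',\qquad\partial_\rho f=-\tfrac12\sin2\vartheta\,f'.
$$
So the left side of (\ref{e:CR}) is $\int_{-\pi/2}^{\pi/2}(\cosh\rho\,e^{-i\vartheta}+\sinh\rho\,e^{i\vartheta})f'\,d\vartheta$. Integration by parts gives the claim.

\medskip
\noindent{\bf Step 2}.\quad{\it A monotone Moser isotopy.} Let $\M$ denote the mean over $\theta\in[0,2\pi]$, and let $E=\C^k\times\{0\}\subset\C^n$. On $E\setminus\{0\}$ define
$$
\sigma_\rho=\M\,\omega_{\theta,\rho}|_E,\qquad
\mu_\rho(w)=-\tfrac12\,\M\,\omega_0\big(\Pi_{\theta,\rho}(w),\partial_\theta\Pi_{\theta,\rho}(w)\big).
$$
The form $\sigma_\rho$ is closed, homogeneous and tame, hence symplectic. The number $-2\pi\mu_\rho(w)$ is the action of the closed curve $\theta\mapsto\Pi_{\theta,\rho}(w)$.

Since $W_{\theta,0}=e^{i\theta}W_{0,0}$, the form $\sigma_0$ is invariant under rotations, and $\mu_0(w)=\frac12\sigma_0(w,iw)$. By Lemma~\ref{lem:Moser}(i) there is a homogeneous diffeomorphism $F_0:\C^k\setminus\{0\}\to E\setminus\{0\}$ with $F_0^*\sigma_0=\omega_0$ and $\mu_0\circ F_0=\frac12|\cdot|^2$.

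Consider the homogeneous vector fields $\xi=(\partial_\rho W)\circ\Pi$ and $\chi=(\partial_\theta W)\circ\Pi$ on $\C^n\setminus\{0\}$, which depend on $(\theta,\rho)$. Differentiating $W^*\omega_{\theta,\rho}=\omega_0$ gives $\partial_\rho\omega_{\theta,\rho}=-d\,\iota_\xi\omega_{\theta,\rho}$. Let $Y_\rho$ be the vector field on $E\setminus\{0\}$, with values in $E$ and independent of $\theta$, which is determined by
\begin{equation}\label{e:Y}
\M\,\omega_{\theta,\rho}(\xi-Y_\rho,v)=0\qquad\hbox{for all }v\in E.
\end{equation}
Then $\partial_\rho\sigma_\rho=-d\,\iota_{Y_\rho}\sigma_\rho$. Since $Y_\rho$ is homogeneous, the equation $\partial_\rho F_\rho=Y_\rho\circ F_\rho$ defines homogeneous diffeomorphisms $F_\rho$ for all $\rho\ge0$, and $F_\rho^*\sigma_\rho=\omega_0$.

Fix $w_0\ne0$, and put $w=F_\rho(w_0)$ and $\Gamma(\theta,\rho)=\Pi_{\theta,\rho}(w)$. Then $\partial_\theta\Gamma=-D\Pi\,\chi$ and $\partial_\rho\Gamma=-D\Pi\,(\xi-Y_\rho)$. The first variation formula for the action of a closed curve gives
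$$
\frac d{d\rho}\mu_\rho(F_\rho(w_0))=-\M\,\omega_0(\partial_\rho\Gamma,\partial_\theta\Gamma)=-\M\,\omega_{\theta,\rho}(\xi-Y_\rho,\chi).
$$
By (\ref{e:CR}),
$$
\chi=2i\sinh\rho\,(\xi-Y_\rho)+\big[\,2i\sinh\rho\,Y_\rho+i\cosh\rho\,w-i\sinh\rho\,\bar w\,\big].
$$
The vector in square brackets lies in $E$ and does not depend on $\theta$, so by (\ref{e:Y}) it contributes nothing. Tameness now yields
$$
\frac d{d\rho}\mu_\rho(F_\rho(w_0))=-2\sinh\rho\;\M\,\omega_{\theta,\rho}\big(\xi-Y_\rho,\,i(\xi-Y_\rho)\big)\le0.
$$
We have shown that
\begin{equation}\label{e:monotone}
F_\rho^*\sigma_\rho=\omega_0\quad\hbox{and}\quad\mu_\rho\circ F_\rho\le\tfrac12|\cdot|^2\qquad\hbox{for all }\rho\ge0.
\end{equation}

\medskip
\noindent{\bf Step 3}.\quad{\it Uniform bounds as $\rho\to\infty$.} On $[-\pi/2,\pi/2]$ consider the even probability densities
$$
\nu_\rho=\tfrac12(\sin\vartheta_\rho)',\qquad\Lambda_\rho=\frac{\cos\vartheta_\rho}{N_\rho},\qquad\hbox{where}\quad N_\rho=\int_{-\pi/2}^{\pi/2}\cos\vartheta_\rho\,dt.
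$$
From $\cos\vartheta_\rho(t)=(1+e^{2\rho}\tan^2t)^{-1/2}$ we see that $N_\rho\to0$ and $e^\rho N_\rho\to\infty$. Hence $\Lambda_\rho$, which decreases in $|t|$, tends to $0$ uniformly outside any neighbourhood of $0$. Both densities converge weakly to the Dirac mass at $0$.

From now on we use the real coordinates $(a,b)$ on $\C^n$ given by $w=2a+iN_\rho b$. They depend on $\rho$ but not on $\theta$. Put $v_z=\partial_pH(x_z)$, so that $\dot q_z=-v_z$ between the jumps. Integrating the imaginary part of (\ref{e:W}) by parts, we find for $|\theta|\le\pi/2$ that $w=W_{\theta,\rho}(z)$ is equivalent to
$$
a=\int q_z(\theta+t)\nu_\rho(t)\,dt,\qquad b=\int v_z(\theta+t)\Lambda_\rho(t)\,dt+\Lambda_\rho(\theta)(q^--q^+).
$$
With $\kappa=\Lambda_\rho(\theta)/(1+\Lambda_\rho(\theta))$ we rewrite this as
\begin{equation}\label{e:Xi}
\Xi_{\theta,\rho}(z)=(a,(1-\kappa)b),
\end{equation}
where
$$
\Xi_{\theta,\rho}(z):=\Big(\int q_z(\theta+t)\nu_\rho\,dt,\ (1-\kappa)\int v_z(\theta+t)\Lambda_\rho\,dt+\kappa(q^--q^+)\Big).
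$$
Let $\mathcal L(q,p)=(q,\partial_pH(q,p))$, a homogeneous diffeomorphism, and let $v^\pm=\partial_pH(x^\pm)$.

We claim that if $\rho_j\to\infty$ and $\theta_j\to\theta_*$, then a subsequence of $\Xi_{\theta_j,\rho_j}$ converges in $C^1$ on the unit sphere to one of the following functions of $z$:
\begin{description}
\item[(a)] $\mathcal L(x_z(\theta_*))$, where $\theta_*\ne0$ and $\kappa\to0$;
\item[(b)] $\big(\alpha q^-+(1-\alpha)q^+,\ q^--q^+\big)$ with $0\le\alpha\le1$, where $\theta_*=0$ and $\kappa\to1$;
\item[(c)] $\big(q^\pm,\ (1-\kappa_*)v^\pm+\kappa_*(q^--q^+)\big)$, where $\theta_*=0$, $\pm\theta_j>0$ and $\kappa\to\kappa_*<1$.
\end{description}
Cases (a) and (b) follow from the concentration of the two densities. In the remaining case $\Lambda_{\rho_j}(\theta_j)$ is bounded, so $\theta_j\neq0$ for large $j$; say $\theta_j>0$. Then $\Lambda_{\rho_j}$ is uniformly bounded on $\{t<-\theta_j\}$, and its mass there tends to $0$. The mass of $\nu_{\rho_j}$ there is $\frac12(1-\sin\vartheta_{\rho_j}(\theta_j))$. This also tends to $0$, because $\cos\vartheta_{\rho_j}(\theta_j)=N_{\rho_j}\Lambda_{\rho_j}(\theta_j)\to0$. This gives (c) with the sign $+$, and $\theta_j<0$ gives the sign $-$.

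Each limit has invertible differential. This is clear in (a). For a variation $\delta z\ne0$, Lemma~\ref{lem:linear}(i) says that
\begin{equation}\label{e:pm}
\omega_0(\delta x^-,\delta x^+)=\langle\delta q^-,\delta p^+\rangle-\langle\delta p^-,\delta q^+\rangle>0.
\end{equation}
A kernel vector in (b) would have $\delta q^-=\delta q^+=0$, contrary to (\ref{e:pm}). A kernel vector in (c) would satisfy
$$
\delta q^\pm=0,\qquad(1-\kappa_*)\,\partial_p^2H(x^\pm)\,\delta p^\pm\pm\kappa_*\,\delta q^\mp=0.
$$
But (\ref{e:pm}) then gives $\pm\langle\delta q^\mp,\delta p^\pm\rangle>0$, so the left side of the second equation has positive scalar product with $\delta p^\pm$.

It follows that $(D\Xi_{\theta,\rho})^{-1}$ is bounded, uniformly for $|\theta|\le\pi/2$ and large $\rho$. By (\ref{e:Xi}) and Euler's identity there is a constant $c_1$ such that, in the coordinates $(a,b)$,
\begin{equation}\label{e:bounds}
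\|D\Pi_{\theta,\rho}\|\le c_1,\qquad|\Pi_{\theta,\rho}(a,b)|\le c_1|(a,b)|.
\end{equation}
For $\theta$ away from $0$, case (a) shows that $\omega_{\theta,\rho}\to(\mathcal L^{-1})^*\omega_0$ uniformly, because $z\mapsto x_z(\theta)$ is symplectic. Together with (\ref{e:bounds}) this gives
\begin{equation}\label{e:limform}
\sigma_\rho\to\sigma_\infty:=(\mathcal L^{-1})^*\omega_0|_E\qquad\hbox{uniformly}.
\end{equation}

\medskip
\noindent{\bf Step 4}.\quad{\it Uniformly for $|(a,b)|=1$, as $\rho\to\infty$,}
\begin{equation}\label{e:limmu}
\mu_\rho(a,b)\ge H(\mathcal L^{-1}(a,b))+R(a)-o(1).
\end{equation}
For $|\theta|\le\pi/2$ put $z(\theta)=\Pi_{\theta,\rho}(a,b)$ and
$$
u(\theta)=(u_q(\theta),u_p(\theta))=x_{z(\theta)}(\theta).
$$
The curve $u$ satisfies $u(-\pi/2)=u(\pi/2)$. It is smooth except at $\theta=0$, where its one-sided values are the points $x^\pm$ belonging to $z(0)$. It has three further properties.

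First, $u\to\mathcal L^{-1}(a,b)$ uniformly for $\theta$ away from $0$, by case (a).

Second, $u_q-a\to0$ uniformly for all $\theta$, including the one-sided values at $0$. Indeed, by (\ref{e:bounds}) we can pass to the limit in (\ref{e:Xi}) along subsequences. This gives $q^-=q^+=a$ in case (b), and $q^\pm=a$ with the appropriate sign in case (c).

Third, $u$ is uniformly bounded and has uniformly bounded variation. To see this, differentiate (\ref{e:Xi}) in $\theta$ and use the bound on $(D\Xi)^{-1}$:
$$
|\dot z(\theta)|\le c_2\big(1+\nu_\rho(\theta)+\Lambda_\rho(\theta)+|\partial_\theta\kappa|\big).
$$
The terms $\nu_\rho$ and $\Lambda_\rho$ come from the jumps of $q_z$ and $v_z$, and each has integral $1$. The function $\kappa$ has values in $[0,1]$ and is monotone on each side of $0$. So $\int|\dot z|\,d\theta$ is bounded, and the same follows for $u$.

Since $\phi^t$ and $-{\rm id}$ preserve $\lambda_0$, we have $\lambda_0(\dot u)=H(u)+\lambda_0(\dot z)$. Hence
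$$
\pi\mu_\rho(a,b)=-\int_{-\pi/2}^{\pi/2}\lambda_0(\dot z)\,d\theta=\int_{-\pi/2}^{\pi/2}H(u)\,d\theta-\int_u\lambda_0,
$$
where $u$ is regarded as a path from $x^+$ to $x^-$. The first integral on the right is $\pi H(\mathcal L^{-1}(a,b))+o(1)$. For the second, write $\lambda_0=q\,dp-\frac12d\langle q,p\rangle$. The second and third properties allow us to replace $u_q$ by $a$, and we get
$$
-\int_u\lambda_0=\tfrac12\langle a,p^+-p^-\rangle+o(1)=\tfrac12\omega_0(x^-,x^+)+o(1).
$$
By (\ref{e:R}), $\omega_0(x^-,x^+)\ge2\pi R(\frac12(q^++q^-))=2\pi R(a)+o(1)$. This proves (\ref{e:limmu}).

\medskip
\noindent{\bf Step 5}.\quad{\it Conclusion.} Write $q=(q',q'')$ and $p=(p',p'')$ with $q',p'\in\R^k$. Then
$$
\mathcal L^{-1}(E\setminus\{0\})=\{z\ne0\mid q''=0,\ \partial_{p''}H=0\}.
$$
By strong convexity this is a smooth graph over $\{(q',p')\ne0\}$. So $\sigma_\infty$ is symplectic, and the projection to $(q',p')$ identifies $(E\setminus\{0\},\sigma_\infty)$ with $C/C^\omega$ minus the origin. It maps the set $\{\mu_\infty\le e\}$ into the reduction of $\{H+R\le e\}$, where
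$$
\mu_\infty(a,b):=H(\mathcal L^{-1}(a,b))+R(a).
$$
This function is positive, continuous and homogeneous of degree two.

Let $\varepsilon>0$. For large $\rho$, (\ref{e:limform}), (\ref{e:limmu}) and Lemma~\ref{lem:Moser}(ii) give a diffeomorphism $g_\rho$ with $g_\rho^*\sigma_\infty=\sigma_\rho$ and $\mu_\infty\circ g_\rho\le(1+\varepsilon)\mu_\rho$. By (\ref{e:monotone}), $g_\rho\circ F_\rho$ embeds the punctured ball
$$
\{0<\pi|w|^2<2\pi e/(1+\varepsilon)\}\subset\C^k
$$
symplectically into $\{\mu_\infty\le e\}$. A punctured ball has the same Gromov width as the ball, since a compactly supported Hamiltonian diffeomorphism moves the puncture as close to the boundary as we like. Letting $\varepsilon\to0$ completes the proof.
\end{proof}

\subsection{Proofs of the two theorems}

\begin{proof}[Proof of Theorem~\ref{th:main}]
After a linear symplectic change of coordinates, $C=\{q_{k+1}=\dots=q_n=0\}$. Write $\tau=\tau(K)$. For $0<T<\tau$ apply Proposition~\ref{prop:ball} with $H=\frac T\pi H_K$, $R=0$ and $e=T/\pi$. This gives $c_G(K_C)\ge2T$, and hence (\ref{e:main}). The volume inequality follows because symplectic embeddings preserve volume.

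If $K$ is Zoll, the characteristic flow is a free circle action of period $2\tau$ on the sphere $\partial K$. By the Gysin sequence, the $(n-1)$-st power of its Euler class generates the top integral cohomology of the orbit space. Thus
$$
n!\,\Vol(K)=\int_{\partial K}\lambda_0\wedge\omega_0^{n-1}=(2\tau)^n.
$$

Suppose now that $K$ is not Zoll. For $0<T\le\tau$ put
$$
d_T=\tfrac12({\rm id}-\varphi_K^T),\qquad m_T=\tfrac12({\rm id}+\varphi_K^T),\qquad
e_T(z)=\omega_0(z,\varphi_K^T(z))=2\omega_0(d_T(z),m_T(z)).
$$
Let $T<\tau$. By (\ref{e:twist}), $\omega_0(\delta d_T,\delta m_T)>0$ for every variation $\delta z\ne0$. In particular $d_T$ is a homogeneous diffeomorphism. Since $\varphi_K^T$ preserves $\lambda_0$, we have $\omega_0(d_T,\delta m_T)=\omega_0(\delta d_T,m_T)$, and so $\delta e_T=4\omega_0(\delta d_T,m_T)$. Therefore the function $f=e_T\circ d_T^{-1}$ has the positive Hessian $4\omega_0(\delta d_T,\delta m_T)$. Being even and homogeneous of degree two, it is the square of a norm. The inequality $|df_{y'}(y)|\le2\sqrt{f(y)f(y')}$ now reads
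\begin{equation}\label{e:CS}
4\,\omega_0(d_T(z),m_T(z'))^2\le e_T(z)\,e_T(z').
\end{equation}

By Proposition~\ref{prop:Zoll} we can fix $z'$ with $m_\tau(z')\ne0$. Put $\ell_T=\omega_0(\cdot,m_T(z'))$. Since $e_T(z')$ is bounded, (\ref{e:CS}) gives a constant $\delta>0$, independent of $T$, with $e_T\ge2\delta\,(\ell_T\circ d_T)^2$. For each $T$, a unitary change of coordinates makes $\ell_T$ a multiple of $q_1$. Proposition~\ref{prop:ball} then applies with $H=\frac T\pi H_K$, $R=\frac\delta\pi\ell_T^2$, $e=T/\pi$ and $k=n$. Letting $T\uparrow\tau$, we obtain
$$
(2\tau)^n\le n!\,\Vol\{H_K+\delta\tau^{-1}\ell_\tau^2\le1\}<n!\,\Vol(K),
$$
because $\ell_\tau\ne0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:shadow}]
Combine (\ref{e:main}), Proposition~\ref{prop:Zoll} and (\ref{e:shadow}).
\end{proof}

\subsection{The Brunn--Minkowski type inequality}

\begin{proof}[Proof of Corollary~\ref{cor:BM}]
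Write $K_1=D$ and $K_2=K$. Choose $0<c_j<2\tau(K_j)$, and put
$$
H_j=\frac{c_j}{2\pi}H_{K_j},\qquad t_j=\frac{c_j^{p/2}}{c_1^{p/2}+c_2^{p/2}}.
$$
Construct the maps $W_{\theta,\rho}$ for both Hamiltonians, and run the proof of Proposition~\ref{prop:ball} with $k=n$ and $R=0$, where $\M$ now also averages over $j$ with the weights $t_j$. Step~2 is unchanged, since the coefficients of (\ref{e:CR}) do not depend on the Hamiltonian. Steps~3 and~4 apply to each $j$ separately, in the same coordinates $(a,b)$. With $z_j=\mathcal L_j^{-1}(a,b)=(a,p_j)$ we obtain
$$
\sigma_\infty=da\wedge d(t_1p_1+t_2p_2),\qquad\mu_\infty=t_1H_1(z_1)+t_2H_2(z_2).
$$
The matrices $\partial_bp_j$ are positive definite. So $(a,b)\mapsto t_1z_1+t_2z_2$ is a homogeneous diffeomorphism, and it pulls $\omega_0$ back to $\sigma_\infty$. As in Step~5, the convex body
$$
X=\{t_1z_1+t_2z_2\mid z_1,z_2\in\R^{2n},\ t_1H_1(z_1)+t_2H_2(z_2)\le1/(2\pi)\}
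$$
has $c_G(X)\ge1$. By the Cauchy--Schwarz inequality and $p\ge2$,
$$
h_X\le\Big(\sum_jt_j\frac{h_{K_j}^2}{c_j}\Big)^{1/2}\le\Big(\sum_jt_j\frac{h_{K_j}^p}{c_j^{p/2}}\Big)^{1/p}=\frac{h_{D+_pK}}{(c_1^{p/2}+c_2^{p/2})^{1/p}}.
$$
Thus $c_G(D+_pK)^{p/2}\ge c_1^{p/2}+c_2^{p/2}$, and we let $c_j\uparrow2\tau(K_j)$. For a Zoll body, $2\tau\le c_G\le c_{\rm EHZ}=2\tau$.
\end{proof}

\section{Proof of Theorem~\ref{th:J}}\label{sec:4}

Let $B_\infty^N$ and $B_1^N$ be the unit balls of $\ell_\infty^N$ and $\ell_1^N$. The next lemma is essentially \cite[Proposition~3.1]{Ka19}. We include a proof because we need positive curvature at every point.

\begin{lemma}\label{lem:cube}
For $N\ge2$ and $\varepsilon>0$ there is a Zoll body $Z\in\Kp(\R^{2N})$ with $c_{\rm EHZ}(Z)=4$ and $Z\subset(1+\varepsilon)(B_\infty^N\times B_1^N)$.
\end{lemma}

\begin{proof}
For $0<e\le1$ let $D_e\subset\R^2$ be the body with support function
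$$
k_e(X,Y)=a_e\big(\sqrt{X^2+e^2Y^2}+\sqrt{e^2X^2+Y^2}\big),
$$
where $a_e\le1$ is chosen so that its area is $4$. It is smooth and positively curved, it lies in $(1+e)[-1,1]^2$, and $D_1$ is a disc. Direct differentiation gives $X^2\partial_X^2k_e\le e\,a_e(|X|+|Y|)\le e\,k_e$.

Fix small $\kappa,\delta>0$ and $0<e_0<\kappa/4$. Choose a smooth function $u:(0,\infty)\to[\kappa,\frac12]$ with $|su'(s)|\le\kappa/4$, equal to $\kappa$ on $[\delta,\infty)$ and to $\frac12$ on some $(0,s_0]$. Define $\alpha,\beta$ by $s\alpha'=u\alpha$, $\alpha(1)=1$ and $\alpha\beta=s$. Both functions have positive derivative, and
$$
\frac{s^2\alpha''}\alpha=su'-u(1-u)\le-\frac\kappa4,\qquad\frac{s^2\beta''}\beta=-su'-u(1-u)\le-\frac\kappa4.
$$
Put $C_s={\rm diag}(\alpha(s),\beta(s))D_{e(s)}$, where $e(s)$ is smooth, equals $e_0$ for $s\ge s_0$ and equals $1$ near $0$. The body $C_s$ has area $4s$. Let $h(s,\gamma)$ be its support function in the direction of angle $\gamma$.

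For $s\ge s_0$ we have $\partial_sh>0$, and the homogeneity of $k=k_{e_0}$ gives
$$
s^2\partial_s^2h=\frac{s^2\alpha''}\alpha X\partial_Xk+\frac{s^2\beta''}\beta Y\partial_Yk+(1-2u)^2X^2\partial_X^2k\le\Big(e_0-\frac\kappa4\Big)h<0.
$$
For $s\le s_0$, both $\alpha$ and $\beta$ are multiples of $\sqrt s$. If $e(s)$ varies slowly enough in $\log s$, then $s\partial_sh/h$ is close to $\frac12$ and $s^2\partial_s^2h/h$ is close to $-\frac14$ there.

Define $G:\R^2\to\R$ by $G(0)=0$ and $G=s$ on $\partial C_s$. This function is even and smooth, and near $0$ it is a positive quadratic form. Its gradient is $(\cos\gamma,\sin\gamma)/\partial_sh$. So its Hessian, written in the coordinates $(s,\gamma)$, is
$$
\frac{-\partial_s^2h\,ds^2+(h+\partial_\gamma^2h)\,d\gamma^2}{\partial_sh},
$$
which is positive definite. Hence $Z=\{\sum_{j=1}^NG(q_j,p_j)\le1\}$ belongs to $\Kp(\R^{2N})$.

Every nonconstant Hamiltonian orbit of $G$ has minimal period $\frac d{ds}{\rm Area}(C_s)=4$. Thus every characteristic on $\partial Z$ is closed, with primitive action $\sum_j4s_j=4$, where $s_j=G(q_j,p_j)$. Finally, $(q_j,p_j)\in C_{\max\{s_j,\delta\}}$, and so on $Z$ we have
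$$
|q_j|\le1+e_0,\qquad\sum_j|p_j|\le(1+e_0)\sum_j\max\{s_j,\delta\}^{1-\kappa}\le(1+e_0)(N^\kappa+N\delta^{1-\kappa}).
$$
Both bounds are at most $1+\varepsilon$ if $\kappa$ and $\delta$ are small.
\end{proof}

\begin{corollary}\label{cor:polar}
Let $\Delta\subset\R^m$ be a symmetric convex body and $r>0$. Every linear reduction and every symplectic projection of $(r\Delta)\times\Delta^\circ$ has Gromov width at least $4r$.
\end{corollary}

\begin{proof}
By a conformally symplectic linear map we may assume $r=1$. By approximation we may assume that
$$
\Delta=\{x\mid|\langle u_j,x\rangle|\le1,\ 1\le j\le N\},\qquad N\ge2.
$$
Put $Ux=(\langle u_j,x\rangle)_j\in\R^N$. As observed in \cite{Ka19}, the map $(Ux,p)\mapsto(x,U^tp)$ identifies the reduction of $B_\infty^N\times B_1^N$ by $({\rm im}\,U)\times\R^N$ with $\Delta\times\Delta^\circ$. A linear reduction of a linear reduction is again a linear reduction. The claim follows from Lemma~\ref{lem:cube}, Theorem~\ref{th:shadow} and (\ref{e:shadow}).
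\end{proof}

Together with $c_{\rm EHZ}(\Delta\times\Delta^\circ)=4$ from \cite{AAKO14}, the case of the trivial reduction is the theorem of \cite{OAI}. For Theorem~\ref{th:J} we use a projection which does not respect the Lagrangian splitting. A related comparison of self-polar bodies with polar products, at the level of volumes, is due to Berezovik and Karasev \cite{BK22}.

\begin{proof}[Proof of Theorem~\ref{th:J}]
Rescale $K$ so that $\|J\|_{K^\circ\to K}=1$. Then $JK^\circ\subset K$. The linear map
$$
(\R^{2n}\times\R^{2n},dx\wedge dy)\to(\R^{2n}\times\R^{2n},\omega_0\oplus(-\omega_0)),\qquad(x,y)\mapsto(x+\tfrac12Jy,\ x-\tfrac12Jy),
$$
is symplectic. Hence $\frac12K+\frac12JK^\circ$ is a symplectic projection of $(\frac12K)\times K^\circ$. It is contained in $K$, so Corollary~\ref{cor:polar} gives $c_G(K)\ge2$. The inequality $c_Z(K)\le2c_G(K)$ follows from (\ref{e:GO}). A self-polar body is symmetric and has $\|J\|_{K^\circ\to K}=1$.

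Optimality of the constant follows from Berezovik's examples \cite{Be23}, or directly as follows. The skew-symmetric matrix of order $2n$ with all entries above the diagonal equal to $1$ is invertible. So there is a basis $u_1,\dots,u_{2n}$ of $\R^{2n}$ with $\omega_0(u_i,u_j)=1$ for all $i<j$. The parallelepiped $K=\{x\mid|\langle u_j,x\rangle|\le1\ \hbox{for all }j\}$ has $\|J\|_{K^\circ\to K}=1$. Let $\eta$ be the antiperiodic polygonal path on $[0,1]$ with edges $Ju_1,\dots,Ju_{2n}$, each traversed in time $1/(2n)$. Then
$$
A(\eta)=\frac12\binom{2n}2,\qquad\int_0^1H_K^*(-J\dot\eta)\,dt=n^2.
$$
By Theorem~\ref{th:Clarke} and (\ref{e:double}), $c_G(K)\le c_{\rm EHZ}(K)\le4n/(2n-1)$, which tends to $2$ as $n\to\infty$.
\end{proof}

\end{document}
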